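# Fourier concentration of DNFs with small term overlaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mansour showed that a size-$s$ DNF is Fourier-concentrated on $s^{O(\log\log s)}$ coefficients, and Lecomte and Tan sharpened this to $s^{O(\log\log k)}$ when each variable occurs in at most $k$ terms. For constant error we prove the stronger bound $\mathrm{poly}(s)\cdot k^{O(\log\log k)}$ under a much weaker hypothesis: each *set of $r$ literals* occurs in at most $k$ terms, where $r$ can be as large as $\log s/(\log\log s)^{C}$. A single variable may occur in any number of terms.

This proves Mansour's conjecture for DNFs whose terms form a combinatorial design with such overlaps. We also prove it for the random DNF on $\log^2 s$ variables that Lecomte and Tan posed as a challenge, for every choice of signs. The conjecture for all DNFs remains open.

## 1 Introduction

How many monomials does a polynomial need in order to approximate a small DNF formula? The best general answer is due to Mansour [Man95], who also proposed what the truth should be [Man94].

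**Mansour's theorem.** *Every size-$s$ DNF is $\epsilon$-concentrated on $(s/\epsilon)^{O(\log\log(s/\epsilon)\log(1/\epsilon))}$ Fourier coefficients.*

**Mansour's conjecture.** *Every size-$s$ DNF is $\epsilon$-concentrated on $s^{O_\epsilon(1)}$ Fourier coefficients.*

Worst-case progress has focused on *read-$k$* DNFs, in which no variable occurs in more than $k$ terms. For constant $\epsilon$, Klivans, Lee, and Wan [KLW10] obtained the bound $s^{O(16^k)}$, Servedio and Tan [ST19] obtained $s^{O(k^{3/2})}$, and Lecomte and Tan [LT21] obtained $s^{O(\log\log k)}$. The last paper also proves the conjecture for read up to $\tilde\Theta(\log\log s)$. None of these results improves on Mansour's theorem once the read is $s^{\Omega(1)}$.

Our main result replaces the read by a smaller parameter. The *$r$-read* of a DNF is the largest number of terms that contain a common set of $r$ literals. The $1$-read is at most the read, and the $r$-read does not increase with $r$.

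**Theorem 1.** *There is an absolute constant $c>0$ such that the following holds. Let $f$ be a size-$s$ DNF with $r$-read at most $k$, where $1\le r\le\log s$ and $k\ge1$. Let $0<\epsilon\le1/2$, and put*
$$w=\log(s/\epsilon),\qquad \Delta=\Big(\frac{\log k}{w}+\Big(\frac rw\Big)^{c}\Big)\log w .$$
*Then $f$ is $\epsilon$-concentrated on $(s/\epsilon)^{O((1+\Delta/\epsilon)\log(1/\epsilon))}$ coefficients.*

*In particular, Mansour's conjecture holds whenever $r\le \log s/(\log\log s)^{1/c}$ and $k\le s^{1/\log\log s}$.*

For constant $\epsilon$ and $r$ in this range, the bound is $\mathrm{poly}(s)\cdot k^{O(\log\log k)}$, because $\log k\cdot\log(w/\log k)\le w$. We may take $k\le s$, so the case $r=1$ already strengthens the bound of [LT21].

The case $r\ge2$ reaches formulas of very large read. For example, take the Nisan–Wigderson design [NW94] formed by the graphs of the polynomials of degree less than $r$ over a finite field, and give its sets arbitrary signs. Every variable occurs in $s^{1-1/r}$ terms, yet the $r$-read is $1$. Theorem 1 gives $\mathrm{poly}(s)$, whereas bounds based on the read give $s^{O(\log\log s)}$.

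Neither range can be extended much without improving Mansour's theorem for *all* DNFs. Any DNF can be padded with very wide terms on fresh variables, a DNF of size $k$ has $1$-read at most $k$, and a DNF of width less than $r$ has $r$-read $0$. Hence the conjecture for $k=s^{\omega(1/\log\log s)}$, or for $r=\omega(\log s/\log\log s)$, would imply the bound $s^{o(\log\log s)}$ in general.

Our second result concerns an example that Lecomte and Tan singled out as perhaps the hardest unsolved case: $s$ random terms of width $\log s$ on only $\log^2s$ variables.

**Theorem 2.** *There is an absolute constant $c'>0$ such that the following holds. Let $s=2^w$ and $n\ge w^2$, and let $V_1,\dots,V_s$ be independent uniform $w$-subsets of $[n]$. With probability $1-O(w^{-1/2})$, every DNF whose terms have variable sets $V_1,\dots,V_s$, with any signs, is $\epsilon$-concentrated on $s^{O(\log(1/\epsilon))}$ coefficients for all $w^{-c'}\le\epsilon\le1/2$.*

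When $\Delta\le\epsilon$, the exponent in Theorem 1 is $O(\log(1/\epsilon))$, as Mansour originally conjectured. When $\epsilon$ is much smaller than $\Delta$, our dependence on $\epsilon$ is worse than that of [LT21]. We have not optimized the constants, and $c$ is very small.

### 1.1 Other related work

Kelman, Kindler, Lifshitz, Minzer, and Safra [KKLMS20] showed that a Boolean function of total influence $I$ is concentrated on $2^{O_\epsilon(I\log(2+I))}$ coefficients. This matches Mansour's bound when $I=\Theta(\log s)$.

Two recent papers bound Fourier entropy. Shmalo [Shm26] proves the entropy–influence inequality for read-$k$ DNFs with constant $O(\log 2k)$, which gives concentration on $s^{O_\epsilon(\log 2k)}$ coefficients. His proof, like ours, splits each derivative according to terms and uses the small support of the pieces. Paraashar and Saurabh [PS26] treat unambiguous DNFs and exact conical juntas.

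### 1.2 Our techniques

Following [LZ19, LT21], we aim to cover a typical Fourier set $S$ by a small union of terms. We allow a few elements of $S$ to remain uncovered, since Mansour's 1-norm bound charges only a factor $O(w)$ for each of them in a width-$w$ DNF.

**Heavy terms.** The influence of a variable splits into pieces, one for each term that contains it. Each piece is supported inside its term. By the uncertainty principle, almost all of its Fourier weight lies on sets in which that term is *heavy*, meaning that the set contains a constant fraction of the term's variables. The exceptional weight is exponentially small. The difficulty is that there are exponentially many pieces, and their exceptional parts could add up coherently.

**Nested restrictions.** We halve the set of variables at random, again and again, and charge each exceptional set to the deepest level at which the term is not heavy. The term is heavy one level further down, so it still meets $S$ substantially. When overlaps are small, few terms can do this at once. Cauchy–Schwarz then loses less than the uncertainty principle gains, and the errors form a rapidly convergent series. This is the main new step (Section 3).

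**Grouping terms.** Terms with large overlaps have to be treated together. After half of the variables are fixed, such terms fall into small components, and we replace each component by a single *block* (Section 4). This use of a random partial assignment resembles Beck's approach to the local lemma [Bec91]. Undoing the restriction costs a factor $2^{O(w\log(1/\epsilon))}$ and a squaring (Section 5).

## 2 Preliminaries

### 2.1 Boolean functions and Fourier analysis

For $F:\{-1,1\}^n\to\mathbb R$, write $\widehat F(S)=\mathbb E[F(x)x^S]$ and $\|F\|^2=\mathbb E[F^2]$. For a family $\mathcal S$ of subsets of $[n]$, let
$$\Pi_{\mathcal S}F=\sum_{S\in\mathcal S}\widehat F(S)x^S.$$
We say $F$ is *$\epsilon$-concentrated* on $\mathcal S$ if $\sum_{S\notin\mathcal S}\widehat F(S)^2\le\epsilon$. The next two facts can be found in [OD14].

**Fact 3.** If $\sum_{S\in\mathcal S}|\widehat F(S)|\le L$, then all but $\epsilon$ of the Fourier weight on $\mathcal S$ lies on at most $L^2/\epsilon$ sets.

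**Fact 4 (Bonami).** If $F$ has degree at most $d$, then $\mathbb E[F^4]\le9^d\,\mathbb E[F^2]^2$.

We also use the uncertainty principle of Donoho and Stark [DS89] in the following form.

**Fact 5.** Let $V\subseteq[n]$, $E\subseteq\{-1,1\}^V$ and $\mathcal T\subseteq2^V$. If $F$ vanishes unless $x_V\in E$, then
$$\sum_{S:\,S\cap V\in\mathcal T}\widehat F(S)^2\le|E|\,|\mathcal T|\,2^{-|V|}\,\|F\|^2 .$$

*Proof.* Fix the variables outside $V$, and call the resulting function $G$. Cauchy–Schwarz gives $\widehat G(R)^2\le|E|2^{-|V|}\|G\|^2$. Sum over $R\in\mathcal T$ and average over the fixed variables. ∎

### 2.2 DNFs

We identify an input $x$ with the set of $n$ literals that it makes true. A *term* is a consistent set of literals, so $x$ satisfies $T$ exactly when $T\subseteq x$, and $T\setminus x$ is the set of literals that $x$ violates. We write $\mathrm{var}(T)$ for the set of variables of $T$.

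A DNF $f=T_1\vee\dots\vee T_s$ takes values in $\{0,1\}$. When $f(x)=1$, let $J(x)$ be the least $j$ with $T_j\subseteq x$.

**Fact 6** ([Man95]; see [OD14, Section 4.4]). There is a constant $C_0\ge8$ such that every DNF $f$ of width at most $w$ satisfies the following.

1. For $\epsilon\le1/2$, it is $\epsilon$-concentrated on the sets of size at most $C_0w\log(1/\epsilon)$.
2. For every integer $q\ge1$, we have $\sum_{|S|\le q}|\widehat f(S)|\le(C_0w)^q$.

### 2.3 Restrictions and useful terms

A *restriction* $\rho$ is also a consistent set of literals. Variables outside $\mathrm{var}(\rho)$, and their literals, are *free*. We write $F_\rho$ for the restricted function. A term $T$ is *alive* if $T\cup\rho$ is consistent.

In $\rho\sim\mathcal R_p$, each variable is independently left free with probability $p$ and is otherwise fixed uniformly. If $p\le1/2$ and $Y$ is a consistent set of literals that are free under $\rho$, then
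$$\Pr[\rho]=\Big(\frac{2p}{1-p}\Big)^{|Y|}\Pr[\rho\cup Y]\le(4p)^{|Y|}\Pr[\rho\cup Y].\tag{1}$$

Call $T_j$ *useful* under $\rho$ if $J(x)=j$ for some $x\supseteq\rho$. This notion and the encoding argument below are due to Lovett, Wu, and Zhang [LWZ20]; see also [Ros20].

**Lemma 7.** *For $p\le1/2$, the expected number of terms of width at most $v$ that are useful under $\rho\sim\mathcal R_p$ is at most $e^{4pv}$.*

*Proof.* If $T_j$ is useful under $\rho$, then it is the first term contained in $\rho'=\rho\cup T_j$. So $(\rho,j)$ is determined by $\rho'$ and the subset $Y=T_j\setminus\rho$ of that term. Summing (1) over $\rho'$ and $Y$ gives at most $(1+4p)^v$. ∎

### 2.4 Miscellaneous

Logarithms are in base 2, and $\mathrm H$ is the binary entropy function. For $\alpha\le1/2$, a set of size $N$ has at most $2^{\mathrm H(\alpha)N}$ subsets of size at most $\alpha N$. For $0\le z\le1/2$, we have $\sum_{i\ge0}z^{2^i}\le2z$.

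We use two Chernoff bounds for a sum $X$ of independent indicators. If $\mathbb EX\ge\mu$, then $\Pr[X\le\mu/2]\le e^{-\mu/8}$. If $\mathbb EX\le\mu$, then $\Pr[X\ge2\mu]\le e^{-\mu/3}$.

## 3 Heavy blocks and nested restrictions

In the following definition, the example to keep in mind is $W_j=T_j$ and $P_j=\{x:J(x)=j\}$.

**Definition 8.** A *block system of scale $v$* is an indexed family of pairs $(W_a,P_a)$. Each *block* $W_a$ is a consistent set of literals with $v\le|W_a|<2v$. The *cells* $P_a\subseteq\{-1,1\}^n$ are pairwise disjoint.

Block $a$ is *present* under $\rho$ if some $x\in P_a$ extends $\rho$. Let $N(\rho)$ be the number of present blocks, and let
$$Z_m(\rho)=\sum_{a\ne a'\text{ present under }\rho}\binom{|W_a\cap W_{a'}|}{m}.$$
The system is *$\gamma$-separated* if it has the following three properties.

- **(B1)** $|W_a\setminus x|\le v/100$ for all $x\in P_a$.
- **(B2)** There are at most $e^{29v}$ blocks, and $\mathbb E_{\rho\sim\mathcal R_p}N(\rho)\le e^{29pv}$ for all $p\le1/2$.
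- **(B3)** For all $p\in\{1,\frac12,\frac14,\dots\}$ and $m\ge1$,
$$\mathbb E_{\rho\sim\mathcal R_p}\big[Z_m(\rho)\,\mathbf 1[N(\rho)\le e^{30pv}]\big]\le e^{60pv}\,\frac{(\gamma v)^m}{m!}.$$

Block $a$ is *heavy* in $S\subseteq[n]$ if $|S\cap\mathrm{var}(W_a)|\ge0.06v$.

Property (B3) holds automatically if any two blocks share at most $\gamma v$ literals. The averaged form is needed only for Theorem 2.

**Lemma 9.** *There is a constant $C_1\ge5$ such that the following holds. Let $M\ge2$, $v\ge C_1\log M$ and $v\le d\le Mv$, and take an $M^{-C_1}$-separated block system of scale $v$.*

*For each literal $\ell$, let $F_\ell:\{-1,1\}^n\to[-1,1]$ vanish outside $\bigcup_{a:\,\ell\in W_a}P_a$. Let $\mathcal U_\ell$ be the family of sets of size at most $d$ in which no block containing $\ell$ is heavy. Then*
$$\sum_\ell\|\Pi_{\mathcal U_\ell}F_\ell\|^2\le v/M .$$

*Proof.* We choose a large constant $C_2\ge1200$, and then a much larger constant $C_1$. Put
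$$\gamma=M^{-C_1},\qquad\tau=C_2\log M,\qquad\eta=\frac1{100\log(2000M)}\ge\frac1{1200\log M}.$$
Let $p_h=2^{-h}$ and $t_h=p_hv$, and let $h^*$ be the last level with $t_{h^*}\ge\tau$. Thus $t_{h^*}<2\tau$. Throughout, $h$ ranges over $0,\dots,h^*$. Put $m_h=\lceil\eta t_h\rceil$. Since $\eta\tau\ge1$, we have $m_h\le2\eta t_h\le t_h/100$.

Draw a chain $[n]=A_0\supseteq A_1\supseteq\dots\supseteq A_{h^*}$ by keeping each element independently with probability $1/2$ at each step. Let $\rho_h(x)$ be the part of $x$ outside $A_h$. For uniform $x$, it has distribution $\mathcal R_{p_h}$.

**Removing atypical inputs.** A restriction $\rho$ has an *$m$-collision* if there are $a\ne a'$ and a set $Y\subseteq W_a\cap W_{a'}$ of $m$ free literals such that both $a$ and $a'$ are present under $\rho\cup Y$. Call $x\in P_a$ *typical* for the chain if, for every $h$:

- **(T1)** $W_a$ has at least $t_h/2$ variables in $A_h$;
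- **(T2)** $W_a\setminus x$ has at most $t_h/50$ variables in $A_h$;
- **(T3)** $N(\rho_h(x))\le e^{30t_h}$;
- **(T4)** $\rho_h(x)$ has no $m_h$-collision.

**Claim 10.** *The probability, over $x$ and the chain, that $x$ lies in a cell and is not typical is at most $8e^{-\tau/300}$.*

*Proof.* Fix $h$ and drop it from the notation. By the Chernoff bounds and (B1), conditions (T1) and (T2) fail with probability at most $e^{-t/8}$ and $e^{-t/300}$. By (B2) and Markov's inequality, (T3) fails with probability at most $e^{-t}$.

Next we show that
$$\Pr[\text{(T3) holds and (T4) fails}]\le(4p)^m\,\mathbb E_{\rho'\sim\mathcal R_p}\big[Z_m(\rho')\mathbf 1[N(\rho')\le e^{30t}]\big].$$
For $p=1$ this holds because a collision forces $Z_m\ge1$. For $p\le1/2$, map a collision $(\rho,a,a',Y)$ to $(\rho',a,a',Y)$, where $\rho'=\rho\cup Y$. This map is injective, and $N(\rho')\le N(\rho)$. At most $Z_m(\rho')$ triples $(a,a',Y)$ occur with a given $\rho'$. Now apply (1).

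By (B3) and $m\ge\eta t$, the right side is at most $e^{60t}(4e\gamma/\eta)^{m}$. Since $1/\eta=O(\log M)$, a large $C_1$ ensures $4e\gamma/\eta\le e^{-61/\eta}$, and the bound becomes $e^{-t}$. Finally, $\sum_h4e^{-t_h/300}\le8e^{-\tau/300}$. ∎

Define $F'_\ell(x)=F_\ell(x)$ if $x$ is typical and at most one block containing $\ell$ is present under $\rho_{h^*}(x)$. Otherwise set $F'_\ell(x)=0$.

Each input lies in the support of at most $2v$ of the functions $F_\ell$, so $\sum_\ell\|F_\ell\|^2\le2v$. Under any $\rho$, at most $Z_1(\rho)$ literals lie in two present blocks. Claim 10 and (B3) with $m=1$ therefore give
$$\mathbb E\sum_\ell\|F_\ell-F'_\ell\|^2\le16v\,e^{-\tau/300}+e^{120\tau}\gamma v.\tag{2}$$

**Splitting by level.** Fix the chain and a literal $\ell$. Write $F'_\ell=\sum_aF_a$, where $F_a=F'_\ell\mathbf 1_{P_a}$ and $a$ ranges over the blocks containing $\ell$.

Say that $a$ is *$h$-heavy* in $S$ if $|S\cap\mathrm{var}(W_a)\cap A_h|\ge0.06t_h$. Define
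$$\mathcal L_{a,h}=\{S:\ a\text{ is not $h$-heavy in $S$, but is $h'$-heavy for all }h<h'\le h^*\},$$
$$\mathcal D_h=\{S:|S\cap A_h|\le2p_hd\},\qquad \mathcal D=\bigcap_h\mathcal D_h,\qquad G_h=\sum_a\Pi_{\mathcal L_{a,h}\cap\mathcal D_h}F_a .$$
If $S\in\mathcal U_\ell$, then no $a$ is $0$-heavy in $S$. So for each $a$, the set $S$ lies in exactly one family $\mathcal L_{a,h}$. Hence
$$\widehat{F'_\ell}(S)=\sum_h\widehat{G_h}(S)\qquad\text{for all }S\in\mathcal U_\ell\cap\mathcal D.\tag{3}$$

The next two claims say that each summand of $G_h$ is small, and that few summands contribute to any one coefficient.

**Claim 11.** $\|\Pi_{\mathcal L_{a,h}}F_a\|^2\le2^{-t_h/10}\|F_a\|^2$.

*Proof.* Assume $F_a\not\equiv0$, and let $V=\mathrm{var}(W_a)\cap A_h$. By (T1), $|V|\ge t_h/2$. By (T2), $F_a$ vanishes unless $x_V$ is within Hamming distance $0.04|V|$ of the assignment given by $W_a$. Every $S\in\mathcal L_{a,h}$ has $|S\cap V|\le0.12|V|$. Since $\mathrm H(0.04)+\mathrm H(0.12)<0.8$, Fact 5 gives the factor $2^{-|V|/5}\le2^{-t_h/10}$. ∎

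**Claim 12.** *Let $\rho$ have free set $A_h$, and let $S\subseteq A_h$ belong to $\mathcal D_h$. At most $2^{t_h/50}$ blocks $a$ satisfy both $S\in\mathcal L_{a,h}$ and $(F_a)_\rho\not\equiv0$.*

*Proof.* For $h=h^*$, the definition of $F'_\ell$ leaves at most one such block.

Let $h<h^*$. For each such $a$, pick $x^a\supseteq\rho$ with $F_a(x^a)\ne0$. Let $Y_a$ consist of the literals of $W_a\cap x^a$ whose variables lie in $S$. Since $a$ is $(h+1)$-heavy, at least $0.03t_h$ variables of $W_a$ lie in $S$. By (T2), $x^a$ violates at most $0.02t_h$ of the corresponding literals. So $|Y_a|\ge t_h/100$.

All the $Y_a$ lie in a set of $2|S|\le4Mt_h$ literals. By (T4), no set of $m=m_h$ literals lies in two of them. Counting $m$-subsets, the number of blocks is at most
$$\frac{(4eMt_h/m)^m}{(t_h/(100m))^m}\le(2000M)^{2\eta t_h}=2^{t_h/50}.\qquad∎$$

**Summing the levels.** Membership in $\mathcal L_{a,h}\cap\mathcal D_h$ depends only on $S\cap A_h$. The corresponding projection therefore commutes with fixing the variables outside $A_h$. Averaging over those fixings $\rho$, and using Cauchy–Schwarz with Claims 12 and 11, we get
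$$\begin{aligned}\|G_h\|^2&=\mathbb E_\rho\sum_{\substack{S\subseteq A_h\\ S\in\mathcal D_h}}\Big(\sum_{a:\,S\in\mathcal L_{a,h}}\widehat{(F_a)_\rho}(S)\Big)^2\\&\le2^{t_h/50}\sum_a\|\Pi_{\mathcal L_{a,h}}F_a\|^2\ \le\ 2^{-t_h/20}\|F_\ell\|^2 .\end{aligned}$$
The last step uses that the cells are disjoint. By (3) and the triangle inequality,
$$\|\Pi_{\mathcal U_\ell\cap\mathcal D}F'_\ell\|\le2\cdot2^{-\tau/40}\|F_\ell\|.\tag{4}$$

A fixed set of size at most $d$ lies in $\mathcal D$ with probability at least $1-\sum_he^{-t_h/3}\ge1/2$. Neither $F_\ell$ nor $\mathcal U_\ell$ depends on the chain, so
$$\|\Pi_{\mathcal U_\ell}F_\ell\|^2\le2\,\mathbb E\|\Pi_{\mathcal U_\ell\cap\mathcal D}F_\ell\|^2\le4\,\mathbb E\|\Pi_{\mathcal U_\ell\cap\mathcal D}F'_\ell\|^2+4\,\mathbb E\|F_\ell-F'_\ell\|^2 .$$
Summing over $\ell$ and using (2) and (4) gives at most
$$v\big(32\cdot2^{-\tau/20}+64e^{-\tau/300}+4e^{120\tau}\gamma\big).$$
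A large $C_2$ makes each of the first two terms in parentheses at most $1/(3M)$. A large $C_1$ then does the same for the third. This proves Lemma 9. ∎

We now turn Lemma 9 into a 1-norm bound. Call a variable $i$ *pivotal* at $x$ if $f(x)=1$ and $f(x^{\oplus i})=0$, where $x^{\oplus i}$ is $x$ with variable $i$ flipped. Suppose we have several block systems whose cells are all disjoint. A pivotal variable $i$ at $x$ is *missed* unless $x\in P_a$ and $i\in\mathrm{var}(W_a)$ for some $a$. Let $\mathrm{miss}(f)$ be the expected number of missed variables at a uniform input.

**Lemma 13.** *Let $f$ be a DNF of width at most $w$. Let $M\ge2$, $v_0\ge C_1\log M$ and $v_0\le d\le Mv_0$. For each $v\in\{v_0,2v_0,4v_0,\dots\}$ with $v\le d$, take a possibly empty $M^{-C_1}$-separated block system of scale $v$. Suppose that all the cells are disjoint, and that any two blocks, of any scales, share at most $v_0^2/(2000d)$ literals.*

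*Then for every integer $q\ge1$ there is a family $\mathcal S$ with*
$$\sum_{S\in\mathcal S}|\widehat f(S)|\le2^{O(d)}(C_0w)^q\qquad\text{and}\qquad\sum_{S\notin\mathcal S,\ |S|\le d}\widehat f(S)^2\le\frac{O(\mathrm{miss}(f)+d/M)}q .$$

*Proof.* Let $v_a$ be the scale of block $a$. For $|S|\le d$, let $U(S)$ be the set of variables of the blocks that are heavy in $S$.

*The heavy blocks have $\sum_av_a<50d$.* Otherwise some of them have total scale between $50d$ and $51d$, and there are at most $51d/v_0$ of these. By inclusion–exclusion, the number of their literals with variables in $S$ is at least
$$0.06\cdot50d-\frac12\Big(\frac{51d}{v_0}\Big)^2\frac{v_0^2}{2000d}>2d,$$
which is impossible.

It follows that $|U(S)|\le100d$. By (B2), the number of families of blocks with total scale at most $50d$ is at most
$$e^{30\cdot50d}\prod_a(1+e^{-30v_a})\le e^{1500d}\exp\Big(\sum_ve^{-v}\Big)=2^{O(d)}.$$
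So $U(S)$ takes $2^{O(d)}$ values.

*The 1-norm.* Let $\mathcal S=\{S:|S|\le d,\ |S\setminus U(S)|\le q\}$. Fix a value $U$ and a subset $S_0\subseteq U$. For $R$ disjoint from $U$, we have $|\widehat f(S_0\cup R)|\le\mathbb E_\sigma|\widehat{f_\sigma}(R)|$, where $\sigma$ is a uniform assignment to $U$. By Fact 6, the sum over $|R|\le q$ is at most $(C_0w)^q$. There are $2^{O(d)}$ choices of $(U,S_0)$, which gives the first bound.

*The remaining weight.* Let $I_i$ be the indicator that $i$ is pivotal. The function $f(x)-I_i(x)=f(x)f(x^{\oplus i})$ does not depend on $x_i$, so $\widehat f(S)=\widehat{I_i}(S)$ whenever $i\in S$. With $\mathcal V_i=\{S:|S|\le d,\ i\notin U(S)\}$, this gives
$$\sum_{|S|\le d}|S\setminus U(S)|\,\widehat f(S)^2\le\sum_i\|\Pi_{\mathcal V_i}I_i\|^2.\tag{5}$$

For a literal $\ell$ of variable $i$, let $F_{\ell,v}$ equal $I_i$ on the cells of the scale-$v$ blocks containing $\ell$, and $0$ elsewhere. Then $I_i$ is the sum of the indicator that $i$ is missed and of the functions $F_{\ell,v}$, taken over both literals of $i$ and all scales. At every scale, $\mathcal V_i\subseteq\mathcal U_\ell$. By the triangle inequality and Lemma 9, the right side of (5) is at most
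$$\Big(\sqrt{\mathrm{miss}(f)}+2\sum_v\sqrt{v/M}\Big)^2=O(\mathrm{miss}(f)+d/M).$$
Markov's inequality finishes the proof. ∎

## 4 How can terms be grouped into blocks?

Call two distinct terms *neighbors* if they share at least $r$ literals. Neighbors cannot serve as separate blocks, and the graph they form may have huge components. We show that the relevant components become small once half of the variables are fixed.

**Lemma 14.** *Let $f$ have width at most $w$ and size at most $2^w$, and suppose that each term has at most $D$ neighbors. Let*
$$\lambda=\lceil\log(9w^2(D+1)^2)\rceil\qquad\text{and}\qquad\max\{1000\lambda,\,3\sqrt{wr}\}\le b\le w .$$
*For each restriction $\rho$ there are block systems on its free variables, of scales $2b,4b,8b,\dots$ below $8w$ and with all cells disjoint, such that:*

1. *each system satisfies (B1) and (B2);*
2. *any two blocks share at most $16w^2r/b^2$ literals;*
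3. *$\mathbb E_{\rho\sim\mathcal R_{1/2}}\,\mathrm{miss}(f_\rho)\le3b$.*

*Proof.* We first examine the terms near a random input. Call $T$ *close* to $x$ if $|T|\ge2b$ and $|T\setminus x|\le\lambda$. If $f(x)=1$ and $|T_{J(x)}|\ge2b$, let $\mathcal C(x)$ be the component of $T_{J(x)}$ in the neighbor graph on the close terms. Otherwise let $\mathcal C(x)$ be empty.

**Claim 15.** *With probability at least $1-1/w$ over $x$, we have $|\mathcal C(x)|\le9w(D+1)$, and there is a set $X$ of fewer than $4w$ literals such that $|T\setminus X|<b$ for all $T\in\mathcal C(x)$.*

*Proof.* Assume $\mathcal C(x)$ is nonempty. We select terms one at a time, starting with $T_{J(x)}$, and let $X$ be the union of the sets $T\cap x$ over the selected terms. Call $T\in\mathcal C(x)$ *absorbed* if $|T\setminus X|<b$.

While $|X|<4w$ and some term is not absorbed, select one that has an absorbed neighbor. Such a term exists because $\mathcal C(x)$ is connected. Each selection adds at least $b-\lambda\ge b/2$ literals to $X$, so at most $9w/b\le b/r$ terms are ever selected.

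An absorbed term has more than $b$ literals in $X$, so it is a selected term or a neighbor of one. If the process ends with $|X|<4w$, then every term is absorbed and both conclusions follow.

The same observation shows that each new term is within distance two of an earlier selected term. It therefore has at most $9w(D+1)^2\le2^\lambda$ possibilities. Over all inputs, the number of possible sequences of selected terms is at most $2^{w+9w\lambda/b}\le2^{1.01w}$.

Suppose the process reaches $|X|\ge4w$. Then the union of the selected terms has $u\ge4w$ literals, and $x$ violates at most $9w\lambda/b\le u/400$ of them. For a fixed sequence, this has probability at most
$$2^{(\mathrm H(1/400)+1/400-1)u}\le2^{-0.9u}\le2^{-3.6w}.$$
A union bound gives $2^{-2w}\le1/w$. ∎

**The construction.** Given $\rho$, call a term *long* if it is alive and has at least $2b$ free literals. For each component $a$ of the neighbor graph on the long terms, build $W_a$ as follows. Start from the empty set. While some term of $a$ has at least $2b$ free variables outside $\mathrm{var}(W_a)$, take the first such term and add its literals on those variables.

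The result is consistent and has size at least $2b$. Every term of $a$ has fewer than $2b$ free variables outside $\mathrm{var}(W_a)$.

Let $P_a$ consist of the inputs $x\supseteq\rho$ such that

- $f(x)=1$ and $T_{J(x)}$ belongs to $a$;
- at least a quarter of the literals of $T_{J(x)}$ are free; and
- $|W_a\setminus x|\le|W_a|/2000$.

Keep the components with $|W_a|<8w$ and $P_a\ne\emptyset$, and sort them by scale. If some scale $v$ has more than $e^{29v}$ blocks, call $\rho$ *crowded* and discard all of its blocks.

**Parts 1 and 2.** Property (B1) and the bound on the number of blocks hold by construction. Regard $f_\rho$ as the DNF formed by the free parts of the alive terms, in their original order. If a block of scale $v$ is present under a further restriction, then one of the terms of its component is useful. That term has width less than $2v+2b\le3v$ in $f_\rho$. Lemma 7 gives $\mathbb EN\le e^{12pv}$, which proves (B2).

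Each kept block is built from at most $4w/b$ terms, and terms in different components share fewer than $r$ literals. This proves part 2.

**Part 3.** Draw $x$ uniformly, and obtain $\rho$ by freeing each variable with probability $1/2$. Each of the following four events has probability at most $1/w$.

(a) *The conclusion of Claim 15 fails.*

(b) *That conclusion holds, but some neighbor $T$ of a term in $\mathcal C(x)$ has $|T\setminus x|>\lambda$ and is alive.* There are at most $9w(D+1)^2$ candidates, and each is alive with probability at most $2^{-\lambda}$.

(c) *$|T_{J(x)}|\ge2b$, but less than a quarter of its literals are free.* This has probability at most $e^{-b/8}$.

(d) *$\rho$ is crowded.* Each block of scale $v$ comes from a component that contains a term of $f$ of width at most $12v$ that is useful under $\rho$. By Lemma 7, the expected number of such terms is at most $e^{24v}$. So this event has probability at most $\sum_ve^{-5v}\le2e^{-10b}$.

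Suppose that none of these events occurs and that $f(x)=1$. Every pivotal variable of $f_\rho$ at $x$ is a free variable of $T_{J(x)}$. If this term is not long, then fewer than $2b$ variables are missed.

If it is long, let $a$ be its component. Since (b) does not occur, $a\subseteq\mathcal C(x)$. Each step in the construction of $W_a$ adds at least $2b$ literals from a single term. Fewer than $b$ of them lie outside $X$, and at most $\lambda$ of them are violated by $x$. Hence
$$|W_a|\le2|X|<8w\qquad\text{and}\qquad|W_a\setminus x|\le\frac{\lambda|W_a|}{2b}\le\frac{|W_a|}{2000}.$$
So $a$ is kept and $x\in P_a$, and again fewer than $2b$ variables are missed.

No input has more than $w$ pivotal variables. The expectation is therefore at most $2b+4\le3b$. ∎

## 5 Proof of our main theorems

Lemmas 13 and 14 together give concentration for a random restriction of $f$. The remaining step is to return to $f$ itself. We do so by combining a partition of the variables with hypercontractivity, in the spirit of [KKLMS20].

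**Lemma 16.** *Let $f:\{-1,1\}^n\to\{0,1\}$ be $\epsilon$-concentrated on the sets of size at most $d$. Suppose that each restriction $\rho$ has a family $\mathcal S_\rho$ of at most $L$ sets, and that*
$$\mathbb E_{\rho\sim\mathcal R_{1/2}}\sum_{R\notin\mathcal S_\rho}\widehat{f_\rho}(R)^2\le\epsilon .$$
*Then $f$ is $12\epsilon$-concentrated on $(9^dL/\epsilon^2)^2$ sets.*

*Proof.* Let $\mathrm{err}(A)$ be the displayed expectation conditioned on the free set being $A$. By averaging, there is a partition $[n]=A\cup B$ with $\mathrm{err}(A)+\mathrm{err}(B)\le2\epsilon$.

Let $g$ be the part of $f$ of degree at most $d$. For $R\subseteq A$ and a uniform assignment $y$ to $B$, put $\phi_R(y)=\widehat{f_y}(R)$ and $\psi_R(y)=\widehat{g_y}(R)$. Define
$$\mathcal P_A=\{R\subseteq A:\Pr_y[R\in\mathcal S_y]\ge\epsilon^29^{-d}\},$$
so that $|\mathcal P_A|\le9^dL/\epsilon^2$.

Each $\psi_R$ has degree at most $d$. For $R\notin\mathcal P_A$, Cauchy–Schwarz and Fact 4 give $\mathbb E[\psi_R^2\,\mathbf 1[R\in\mathcal S_y]]\le\epsilon\,\mathbb E[\psi_R^2]$. We split according to whether $R\in\mathcal S_y$, and use $\phi_R^2\le2\psi_R^2+2(\phi_R-\psi_R)^2$ when it is. This gives
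$$\sum_{S:\,S\cap A\notin\mathcal P_A}\widehat f(S)^2=\sum_{R\notin\mathcal P_A}\mathbb E[\phi_R^2]\le\mathrm{err}(A)+2\epsilon\|g\|^2+2\|f-g\|^2\le6\epsilon .$$
Define $\mathcal P_B$ symmetrically. Then $f$ is $12\epsilon$-concentrated on the sets $R\cup R'$ with $R\in\mathcal P_A$ and $R'\in\mathcal P_B$. ∎

### 5.1 DNFs of small $r$-read

**Theorem 17** ("width" version of Theorem 1). *Let $w\ge2$, $1\le r\le w$, $k\ge1$ and $0<\epsilon\le1/2$. Let $f$ have width at most $w$, size at most $2^w$, and $r$-read at most $k$. With $c=1/(C_1+3)$ and $\Delta=\big(\frac{\log k}w+(r/w)^c\big)\log w$, the function $f$ is $\epsilon$-concentrated on $2^{O(w(1+\Delta/\epsilon)\log(1/\epsilon))}$ coefficients.*

*Proof.* We may assume that $w$ is an integer. It suffices to prove $O(\epsilon)$-concentration, since we can then rescale $\epsilon$.

Every term has at most $D=k\binom wr$ neighbors. Take $\lambda$ as in Lemma 14, and set
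$$d=C_0w\log(1/\epsilon),\qquad b=\max\{1000\lambda,\ d(r/d)^c\},\qquad q=\lceil b/\epsilon\rceil .$$
Both $\log w$ and $\log\binom wr$ are $O(w(r/w)^c)$, so $b\log w=O(w\Delta\log(1/\epsilon))$. It is therefore enough to prove concentration on $2^{O(d+q\log w)}$ sets. If $b>w$, then $d=O(q)$, and this follows from Facts 3 and 6.

So assume $b\le w$, and put $M=d/b\ge8$ and $v_0=2b$. The inequality $b\ge d(r/d)^c$ is equivalent to
$$r\le bM^{-C_1-2}.$$
This implies $v_0\ge C_1\log M$. Since $M\ge8w/b$, it also implies $b\ge3\sqrt{wr}$. So Lemma 14 applies, and any two of its blocks share at most
$$\frac{16w^2r}{b^2}\le M^2r\le M^{-C_1}b\le\frac{v_0^2}{2000d}$$
literals. In particular, every system is $M^{-C_1}$-separated, and Lemma 13 applies to each $f_\rho$.

Lemma 13 and Fact 3 give a family $\mathcal S_\rho$ of at most $2^{O(d)}(C_0w)^{2q}/\epsilon$ sets. The expected weight of $f_\rho$ above degree $d$ is at most that of $f$, which is at most $\epsilon$ by Fact 6. Hence the expected weight outside $\mathcal S_\rho$ is at most
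$$2\epsilon+\frac{O(\mathbb E\,\mathrm{miss}(f_\rho)+d/M)}q=2\epsilon+\frac{O(b)}q=O(\epsilon).$$
Lemma 16 now gives $O(\epsilon)$-concentration on $2^{O(d+q\log w)}$ sets. ∎

*Proof of Theorem 1.* Put $w'=\log(4s/\epsilon)$, and delete the terms of width greater than $w'$. The resulting DNF $g$ has $r$-read at most $k$, and $\|f-g\|^2\le\epsilon/4$. Apply Theorem 17 to $g$ with width $w'$ and error $\epsilon/4$. By the triangle inequality, $f$ is $\epsilon$-concentrated on the same family. Since $w'=w+2$, this is the stated bound. ∎

### 5.2 Random DNFs on few variables

Here the terms themselves serve as blocks. Their largest overlaps are too big for Theorem 1, but their typical overlaps are small enough for (B3).

*Proof of Theorem 2.* We may assume that $w$ is large. Let $o_{jj'}=|V_j\cap V_{j'}|$, and put
$$\Sigma_m=4^{-w}\sum_{j\ne j'}2^{o_{jj'}}\binom{o_{jj'}}m .$$
For a single pair, $\mathbb E\binom ol\le\binom wl(w/n)^l\le1/l!$. The identity $2^o\binom om=2^m\sum_{l\ge m}\binom ol\binom lm$ then gives $\mathbb E\,\Sigma_m\le e\,2^m/m!$. By Markov's inequality and a union bound, with probability $1-O(w^{-1/2})$ we have
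$$\Sigma_m\le w^{m/2}/m!\qquad\text{for all }m\ge1.\tag{6}$$
This event does not involve the signs. Assume that it holds, and fix any signs.

Take the block system of scale $w$ with $W_j=T_j$ and $P_j=\{x:J(x)=j\}$. Then $\mathrm{miss}(f)=0$, property (B1) is immediate, and (B2) follows from Lemma 7.

Under $\mathcal R_p$, two terms that share $o$ variables are both alive with probability at most
$$\Big(\frac{1+p}2\Big)^{2w-o}\le e^{2pw}\,4^{-w}\,2^o .$$
So $\mathbb EZ_m\le e^{2pw}\Sigma_m$, and by (6) the system is $w^{-1/2}$-separated. Moreover, if some pair has overlap $o\ge1$, then (6) with $m=o$ gives $4^{-w}\le(e\sqrt w/o)^o$. Thus every overlap is $O(w/\log w)$.

Apply Lemma 13 with
$$v_0=w,\qquad d=C_0w\log(3/\epsilon),\qquad M=w^{1/(2C_1)},\qquad q=\lceil w/\log w\rceil .$$
If $\epsilon\ge w^{-c'}$ for a small enough $c'$, then $d\le Mw$ and every overlap is at most $w^2/(2000d)$, so the hypotheses hold. We obtain a family of 1-norm $2^{O(d)}$ that omits weight $O(\log^2w/M)\le\epsilon/3$ up to degree $d$. Facts 3 and 6, each with error $\epsilon/3$, give $\epsilon$-concentration on $2^{O(d)}/\epsilon=s^{O(\log(1/\epsilon))}$ coefficients. ∎

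## 6 Conclusion

We have not improved Mansour's bound for arbitrary DNFs. We close with two smaller questions, and with the point at which our method stops.

### 6.1 Open problems

The first question is whether Theorem 1 holds with $c=1$. This would bring $r$ up to $\log s/\log\log s$, the limit described in the introduction. The second is whether the factor $1/\epsilon$ can be removed from the exponent. It comes from the use of Markov's inequality in Lemma 13, so one would need an exponential tail bound on the number of uncovered variables.

### 6.2 What would a counterexample look like?

By Theorem 1, a counterexample to Mansour's conjecture must have a set of $\log s/(\log\log s)^{O(1)}$ literals that lies in more than $s^{1/\log\log s}$ terms. Such families of terms arise when a conjunction of many smaller DNFs is multiplied out. Their terms overlap at every scale, so the counting in Claim 12 no longer applies. Extending Lemma 9 to disjunctions of such products, over shared variables, seems to be the natural next step.
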